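\documentclass[11pt,leqno]{article}
\usepackage{amssymb,amsthm,amsmath,mathrsfs,fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{remarks}[theorem]{Remarks}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\cInd}{c-Ind}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Cone}{Cone}
\newcommand{\bA}{{\mathbb A}}
\newcommand{\bB}{{\mathbb B}}
\newcommand{\bC}{{\mathbb C}}
\newcommand{\bF}{{\mathbb F}}
\newcommand{\bH}{{\mathbb H}}
\newcommand{\bI}{{\mathbb I}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\cA}{{\mathcal A}}
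\newcommand{\cC}{{\mathcal C}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\sL}{{\mathscr L}}
\newcommand{\fl}{{\mathfrak l}}
\newcommand{\fn}{{\mathfrak n}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\fq}{{\mathfrak q}}
\newcommand{\ba}{{\mathbf a}}
\newcommand{\bn}{{\mathbf n}}
\newcommand{\Nm}{{\mathrm N}}
\newcommand{\sm}{{\mathrm{sm}}}
\newcommand{\ur}{{\mathrm{ur}}}
\newcommand{\wP}{\widetilde{P}}
\newcommand{\vep}{\varepsilon}
\newcommand{\lra}{\longrightarrow}
\newcommand{\noi}{\noindent}

\begin{document}

\title{On exceptional zeros of elliptic curves of analytic rank one\\ over totally real fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $E$ be a modular elliptic curve of analytic rank one over a totally real field $F$. Assume that $E$ is ordinary at the primes above an odd prime $p$ and has split multiplicative reduction at $r\ge 1$ of them. We prove the formula of Mazur, Tate and Teitelbaum for the $(r+1)$-st Taylor coefficient of the $p$-adic $L$-function of $E$, provided that $[F:\bQ]$ is odd or that $E$ has potentially multiplicative reduction at a prime not above $p$. No assumption is made on the ramification of $p$, on the Galois module $E[p]$ or on the $\sL$-invariants. We also prove a formula in several variables over CM extensions of $F$.
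\end{abstract}

\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

This paper is concerned with the $p$-adic Birch and Swinnerton-Dyer conjecture of Mazur, Tate and Teitelbaum \cite{mtt} in the presence of exceptional zeros. We prove its leading term formula for modular elliptic curves of analytic rank one over totally real fields, with any number of exceptional primes. We need a parity hypothesis, which is empty if the field has odd degree.

In analytic rank zero the formula is due to Greenberg and Stevens \cite{gs} over $\bQ$. Over totally real fields it was conjectured by Hida \cite{hida3} and proved by Spie{\ss} \cite{spiess1}, after work of Mok \cite{mok}; see also \cite{bdj}. The cohomology theories of \cite{spiess2} were introduced to supply the infinitesimal deformations needed in that case. In analytic rank one and without exceptional primes the formula follows from the $p$-adic Gross--Zagier theorems of Perrin-Riou \cite{pr} and Disegni \cite{dis1,dis2,dis3}. With an exceptional prime it has been known only for $F=\bQ$. There Venerucci \cite{ven} proved it up to a nonzero rational factor under some hypotheses (see also \cite{buy}), and Disegni \cite{dis4} obtained the exact formula when $p\ge 5$ and $E$ has a second prime of multiplicative reduction. These proofs depend on the Beilinson--Kato classes, which have no known analogue for $F\ne\bQ$.

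We consider the following situation. Let $F$ be a totally real field of degree $d$, let $p$ be an odd prime and fix an isomorphism $\bC\cong\bC_p$. Let $E/F$ be a modular elliptic curve with good ordinary or multiplicative reduction at every $\fp\mid p$. We assume that the set $S$ of primes above $p$ of split multiplicative reduction has $r\ge 1$ elements. In particular $E$ has no complex multiplication. The letter $k$ denotes either $F$ or a CM quadratic extension $K$ of $F$ in which all primes above $p$ split, and $S_k$ denotes the set of primes of $k$ above $S$. For $v\in S_k$ let $q_v\in k_v^*$ be the Tate period and put $m_v=\ord_v(q_v)$.

Let $\Gamma_k$ be the Galois group of the compositum of all $\bZ_p$-extensions of $k$, viewed as a quotient of the idele class group. There is a bounded $\bC_p$-valued measure $\mu$ on $\Gamma_k$ with
\[
\int\chi\, d\mu\,=\,\prod_{v\mid p}e_v(\chi_v)\cdot L(E/k,\chi,1)
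\]
for all $\chi$ of finite order. The $e_v$ are the usual multipliers, recalled in \eqref{ev}. We do not divide by a period, since it would occur on both sides of our formulas. For $l\in\Hom(\Gamma_k,\bZ_p)$ and $s$ near $0$ put
\[
L_p(E/k,l;s)=\int\exp(s\,l)\,d\mu,\qquad e=\prod_{\fp\mid p,\ \fp\notin S}e_{\fp}(1)\ne 0 .
\]
The cyclotomic $p$-adic $L$-function is obtained from the $l$ with $l_{\fp}=\log_p\circ\,\Nm_{F_{\fp}/\bQ_p}$ for $\fp\mid p$. For this $l$ the number $\sL_{\fp}=l_{\fp}(q_{\fp})/m_{\fp}$ is the $\sL$-invariant of $E$ at $\fp\in S$.

The extended Mordell--Weil group $E^{\dagger}(k)$ consists of the points $P\in E(k)$ together with lifts $u_v\in k_v^*$, $v\in S_k$, under the Tate parametrizations. It contains the periods $q_v$. It carries a symmetric $p$-adic height pairing $h_l$ with
\begin{equation}
\label{hq}
h_l(q_v,\wP)\,=\,l_v(u_v)\qquad\mbox{for }\wP=(P,(u_v)_v)
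\end{equation}
(see \cite{mtt}, \cite[Ch.\ 11]{nek1}, \cite{dis4}). We normalize $h_l$ and the N\'eron--Tate pairing $\hat h_k$ relative to $k$, so that the local terms of $h_l$ at $v\nmid p$ are those of $\hat h_k$ with $\log|\cdot|_v$ replaced by $l_v$. For $P\in E(k)$ let $R_l(P)$ be the determinant of $h_l$ on the elements $\wP$ and $q_v$, $v\in S_k$. It does not depend on the lift $\wP$.
\medskip

\noi {\bf The formula over $F$.} Assume that $L(E,s)$ has a simple zero at $s=1$ and that
\begin{itemize}
\item[(H)] $d$ is odd, or $E$ has potentially multiplicative reduction at a prime not above $p$.
\end{itemize}
Let $P\in E(F)$ be a point of infinite order. We prove (Theorem \ref{thm:F})
\begin{equation}
\label{mainF}
L_p(E/F,l;s)\,=\,e\cdot\frac{R_l(P)}{\prod_{\fp\in S}m_{\fp}}\cdot\frac{L'(E,1)}{\hat h_F(P,P)}\cdot s^{r+1}+O(s^{r+2}).
\end{equation}
If $l$ is cyclotomic and all $\sL_{\fp}$ are nonzero, then $R_l(P)/\prod m_{\fp}$ is $\prod\sL_{\fp}$ times the Schneider height of $P$. Thus \eqref{mainF} is the conjecture of \cite{mtt}, as extended to number fields in \cite{dis4}, with the order of the Tate--Shafarevich group replaced by its analytic order. For $F=\bQ$ it holds for every odd $p$ without further hypotheses.
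\medskip

\noi {\bf The formula over a CM field.} Assume that $L(E/K,s)$ has a simple zero at $s=1$ and that $\sL_{\fp}\ne0$ for all $\fp\in S$. The second condition holds whenever $F_{\fp}=\bQ_p$, by \cite{bdgp}. For $P\in E(K)$ of infinite order and every $l\in\Hom(\Gamma_K,\bZ_p)$ we prove (Theorem \ref{thm:K})
\begin{equation}
\label{mainK}
L_p(E/K,l;s)\,=\,e^2\cdot\frac{R_l(P)}{\prod_{v\in S_K}m_v}\cdot\frac{L'(E/K,1)}{\hat h_K(P,P)}\cdot s^{2r+1}+O(s^{2r+2}).
\end{equation}
This is the conjecture of \cite{dis4} in at least $d+1$ variables. The case $F=\bQ$ is treated there under additional hypotheses.
\medskip

\noi {\bf The method.} The $p$-adic Gross--Zagier formula computes a first cyclotomic derivative, whereas \eqref{mainF} concerns a derivative of order $r+1$. To pass from one to the other we enlarge the space of characters. By allowing tame ramification at auxiliary primes and passing to a limit we obtain a $p$-adic $L$-function for which the local components $x_v$, $v\in S_k$, of an infinitesimal character $x$ are independent variables. Its leading term is forced to have the shape
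\[
\lambda(x)\prod_v\ell_v(x)-\sum_vB_v(x_v,x_v)\prod_{w\ne v}\ell_w(x),\qquad \ell_v(x)=x_v(q_v)/m_v,
\]
with a linear form $\lambda$ and local quadratic forms $B_v$. For $k=K$ the values of $\lambda$ and $B_v$ that we need can be read off from the first cyclotomic derivative along the anticyclotomic subspace. That derivative is the height of a family of Heegner classes, and the leading term of the family is determined by local class field theory.

Several of the tools have been used before. The cohomological construction of the measures follows \cite{spiess1}, \cite{deppe} and \cite{bg}. Deformations of principal series as coefficients come from \cite{spiess2} and \cite{gr}. Tame twists were used to avoid trivial zeros by Wiles \cite{wiles}, and families over auxiliary primes occur for modular symbols in \cite{kn} and for Heegner classes in \cite{sweeting}. Our Proposition \ref{prop:lead} is an analogue of a conjecture of Bertolini and Darmon \cite{bd}; first derivatives of Heegner classes at an exceptional prime were computed in \cite{castella} and \cite{molina}.

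The paper is organized as follows. In section \ref{sec:meas} we construct measures with tame level and prove a vanishing statement for them that is uniform in the level. In section \ref{sec:aux} we choose the auxiliary primes and derive the shape of the leading term. Section \ref{sec:heeg} deals with the Heegner classes. The two sides are compared in section \ref{sec:main}.

\section{Modular symbols with coefficients in principal series}
\label{sec:meas}

\subsection{Notation and local preliminaries}

Put $G=\PGL_2/k$, $\ba(t)=\left(\begin{smallmatrix}t&0\\0&1\end{smallmatrix}\right)$ and $\bn(x)=\left(\begin{smallmatrix}1&x\\0&1\end{smallmatrix}\right)$. The subscript $+$ indicates total positivity. The number of real places of $k$ is denoted by $r_1$, so $r_1\in\{d,0\}$. In both cases $\cO_k^*$ has rank $d-1$. For a finite place $v$ let $\cO_v$ be the valuation ring, $\varpi_v$ a uniformizer and $\bF_v$ the residue field, of order $\Nm v$. Let $\Pi$ be the cuspidal automorphic representation of $G(\bA_k)$ attached to $E/k$, let $\fn$ be the prime-to-$p$ part of its conductor and let $a_v$ be its Hecke eigenvalues. For $v\mid p$ let $\alpha_v\in\bZ_p^*$ be the unit root of Frobenius, so $\alpha_v=1$ if and only if $v\in S_k$. Homomorphisms of topological groups are always continuous.

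A {\it coefficient ring} is a complete noetherian local $\bZ_p$-algebra $R$ with finite residue field. For $v\mid p$ and a character $\xi:k_v^*\to R^*$ let $I(\xi)$ be the module of continuous maps $\beta:k_v^2\setminus\{0\}\to R$ with $\beta(tx)=\xi(t)^2\beta(x)$. The group $G(k_v)$ acts by $(g\beta)(x)=\xi(\det g)\beta(g^{-1}x)$. We regard the support of $\beta$ as a subset of $\bP^1(k_v)$, with coordinate $z=x_1/x_2$, and put
\[
\beta_v^0(x)=\xi(x_2)^2\,1_{\cO_v}(z).
\]
A {\it disc} is a translate $D=g\cO_v$ in $\bP^1(k_v)$. The stabilizer of $\cO_v$ is an Iwahori subgroup $J$, and every disc is the disjoint union of its $\Nm v$ maximal proper subdiscs.

\begin{lemma}
\label{lem:res}
Let $R$ be finite. Let $\cA\subseteq I(\xi)$ be a $J$-stable submodule consisting of functions supported in $\cO_v$. Assume that $\beta_v^0\in\cA$ and that restriction to $\varpi_v\cO_v$ maps $\cA$ into $\ba(\varpi_v)\cA$. Write $\cInd_J^{G(k_v)}\cA=\bigoplus_D\cA(D)$ with $\cA(g\cO_v)=g\cA$, and let $U$ be the endomorphism given by restriction to the maximal proper subdiscs. Then
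\[
0\lra\cInd_J^{G(k_v)}\cA\stackrel{1-U}{\lra}\cInd_J^{G(k_v)}\cA\lra I(\xi)\lra0
\]
is exact.
\end{lemma}

\begin{proof}
Every element of $I(\xi)$ is locally a constant multiple of a translate of $\beta_v^0$. This gives surjectivity. Modulo the image of $1-U$ every element of $\bigoplus\cA(D)$ can be subdivided so that it is supported on pairwise disjoint discs. This gives exactness in the middle. Finally, discs correspond to oriented edges of the Bruhat--Tits tree, and $U^j$ moves an edge by $j$ steps without backtracking. Hence no nonzero element is fixed by $U$.
\end{proof}

A finite module $\cA$ with these properties always exists: multiply $\beta_v^0$ by the functions on $\cO_v/\varpi_v^j$, for $j$ large.

For $v\nmid p$ let $M_v$ be the compact induction of $R$ from the local subgroup of type $\Gamma_0(\fn)$, and let $\beta_v^0$ be its standard generator. Let $Q$ be a finite set of primes of $k$ not dividing $p\fn$. We define $k_v^*$-equivariant maps $\delta_v$, where $k_v^*$ acts on the targets through $\ba$, by
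\[
\begin{array}{lll}
\delta_v:C_c(k_v^*,R)\to I(\xi), & \delta_v(g)(x)=\xi(x_1x_2)\,g(z) & (v\mid p),\\[2pt]
\delta_v:C_c(k_v^*/(1+\varpi_v\cO_v),R)\to M_v, & \delta_v(1_{1+\varpi_v\cO_v})=\bn(\varpi_v^{-1})\beta_v^0 & (v\in Q),\\[2pt]
\delta_v:C_c(k_v^*/\cO_v^*,R)\to M_v, & \delta_v(1_{\cO_v^*})=\beta_v^0 & (\mbox{otherwise}).
\end{array}
\]

For $v\mid p$ let $\xi_v^0$ be the unramified character with $\xi^0_v(\varpi_v)=\alpha_v$. Then $\Pi_v$ is a quotient of the smooth representation $I(\xi^0_v)$ over $\bC_p$. For $v\nmid p$ we map $\beta_v^0$ to the new vector. We use Whittaker models for additive characters $\psi_v$ of conductor $\cO_v$, normalized so that $\beta_v^0$ takes the value $1$ at the identity. If $k=K$ we take the same $\psi_v$ at conjugate split places. Let $Z_v(W,\chi)$ be the value at $s=1/2$ of
\[
L(s,\Pi_v\otimes\chi)^{-1}\int_{k_v^*}W(\ba(t))\chi(t)|t|^{s-1/2}\,d^*t ,
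\]
where $\cO_v^*$ has volume $1$, and put $e_v(\chi)=Z_v(\delta_v(\chi1_{\cO_v^*}),\chi)$. The Whittaker functional on $I(\xi_v^0)$ is $\beta\mapsto\int\beta(z,1)\psi_v(z)dz$. Hence for $v\mid p$
\begin{equation}
\label{ev}
e_v(\chi)=\begin{cases}
\alpha_v^{-f}\sum_{z\in(\cO_v/\varpi_v^f)^*}\chi(z\varpi_v^{-f})\psi_v(z\varpi_v^{-f})&\mbox{if $\chi$ has conductor $f>0$,}\\
1-\alpha_v^{-1}\chi(\varpi_v)^{-1}&\mbox{if $f=0$ and $v$ is multiplicative,}\\
(1-\alpha_v^{-1}\chi(\varpi_v)^{-1})(1-\alpha_v^{-1}\chi(\varpi_v))&\mbox{if $f=0$ and $v$ is good.}
\end{cases}
\end{equation}
We also record the relations
\begin{equation}
\label{rel}
\delta_v(1_{\cO_v^*})=(1-\ba(\varpi_v))\beta_v^0\quad(v\in S_k),\qquad
\ba(\varpi_v)\delta_v(1_{\cO_v^*})=(a_v-\ba(\varpi_v)-\ba(\varpi_v^{-1}))\beta_v^0\quad(v\in Q)
\end{equation}
in $\Pi_v$. By the second, $e_v(\chi)=a_v\chi(\varpi_v)-\chi(\varpi_v)^2-1$ for $v\in Q$ and unramified $\chi$.

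\subsection{The groups $\bH^i(\xi)$ and their measures}

Let $\xi=(\xi_v)_{v\mid p}$ be a family of characters with values in $R^*$ and let $\Delta$ be the group of divisors of degree zero on $\bP^1(k)$. For finite $R$ put $M(\xi)=\bigotimes_{v\mid p}I(\xi_v)\otimes\bigotimes'_{v\nmid p}M_v$ and
\[
\bH^i(\xi)\,=\,H^{i-1}\bigl(G(k)_+,\Hom_R(\Delta\otimes M(\xi),R)\bigr).
\]
Let $C^{\bullet}(\xi)$ be the standard cochain complex, shifted so that it computes $\bH^{\bullet}(\xi)$. For general $R$ we define $C^{\bullet}(\xi)$ as the limit over the finite quotients of $R$, and $\bH^{\bullet}(\xi)$ as its cohomology. The Hecke operators away from $p\fn$ act on these complexes.

Let $R$ be the valuation ring of a sufficiently large $p$-adic field. We call $\xi$ {\it classical} of weight $\nu$ if $\xi_v=\xi_v^{\sm}\prod_{\sigma}\sigma^{\nu_{\sigma}}$ for all $v\mid p$. Here $\xi_v^{\sm}$ is unramified, $\sigma$ runs through the embeddings of $k_v$, and the $\nu_{\sigma}\ge0$ are integers.

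\begin{lemma}
\label{lem:coh}
(a) The complex $C^{\bullet}(\xi)$ is homotopy equivalent to a bounded below complex of finite free $R$-modules. Its formation commutes with finite base change.
\medskip

\noi (b) Let $\xi$ be classical of weight $\nu$. Then $\bH^i(\xi)[1/p]=0$ for large $i$. Let $\Pi'$ be a cuspidal cohomological representation of $G(\bA_k)$ of weight $2\nu+2$ and prime-to-$p$ conductor $\fn$, such that $\Pi'_v$ is a quotient of $I(\xi_v^{\sm})$ for $v\mid p$. Then the generalized Hecke eigenspace of $\Pi'$ in $\bH^i(\xi)[1/p]$ is zero for $i<d$ and has dimension $2^{r_1}$ for $i=d$.
\end{lemma}

\begin{proof}
Let $Y$ be the locally symmetric orbifold of level $\Gamma_0(\fn)$ and of Iwahori level at $p$. If the $I(\xi_v)$ are replaced by modules $\cInd\cA_v$, the groups above become the cohomology of $Y$ with compact support and coefficients in the dual of $\bigotimes\cA_v$. So by Lemma \ref{lem:res} the complex $C^{\bullet}(\xi)$ is quasi-isomorphic to the Koszul complex of the operators $1-U$ on $R\Gamma_c(Y,(\bigotimes\cA_v)^{\vee})$. In particular $\bH^i(\xi)$ is finite if $R$ is finite. In general the terms of $C^{\bullet}(\xi)$ are products of copies of $R$ and the differentials are continuous. Such a complex is homotopy equivalent to a minimal one, whose ranks are the dimensions of the cohomology over the residue field. This proves (a).

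For (b) we take for $\cA_v$ the product of $\beta_v^0$ with the $R$-valued functions on $\cO_v$ that are polynomials of degree $\le2\nu_{\sigma}$ in the $\sigma(z)$. Lemma \ref{lem:res} applies modulo every power of $p$. After inverting $p$ we obtain the cohomology of $Y$ with algebraic coefficients, and $U$ becomes the usual Hecke operator at $v$ divided by $\xi_v^{\sm}(\varpi_v)$. By \cite{harder} and strong multiplicity one, the $\Pi'$-part of this cohomology vanishes in degrees $<d$. In degree $d$ it consists of $2^{r_1}$ copies of the vectors in $\Pi'_f$ of the given level. The eigenvalue $\xi_v^{\sm}(\varpi_v)$ occurs exactly once in $(\Pi'_v)^J$, because it has valuation $\le 0$ and the only other possible eigenvalue is $\Nm v/\xi_v^{\sm}(\varpi_v)$. The assertion follows.
\end{proof}

Put $U_Q=\prod_{v\in Q}(1+\varpi_v\cO_v)\times\prod_{v\nmid p,\,v\notin Q}\cO_v^*$. Let $\cC_Q$ be the maximal pro-$p$ quotient of $\bA_f^*/k_+^*U_Q$, where $\bA_f$ denotes the finite adeles of $k$. The maps $\delta_v$ define a map $\delta:C_c(\bA_f^*/U_Q,R)\to M(\xi)$. By Shapiro's Lemma $H_{d-1}(k_+^*,C_c(\bA_f^*/\widehat{\cO}_k^*,\bZ))$ is a sum of copies of $H_{d-1}(\cO_{k,+}^*,\bZ)$ indexed by the narrow ideal classes. Let $\eta$ be the element each of whose components is the fundamental class of a fixed free subgroup of rank $d-1$. It is invariant under translation by $\bA_f^*$.

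Let $\Phi\in\bH^d(\xi)$. We restrict $\Phi$ to $\ba(k_+^*)$, evaluate it on the divisor $(\infty)-(0)$ and compose with $\delta$. This gives a class $\delta^*\Phi$. As in \cite{spiess1} we obtain an $R$-valued measure on $\cC_Q$ by
\[
\mu_{\Phi,Q}(g)\,=\,\delta^*\Phi\cap(g\cdot\eta).
\]
The formula is to be read in the finite quotients of $R$, and the construction commutes with change of $R$.

\begin{prop}
\label{prop:int}
There exist a class $\Phi_0\in\bH^d(\xi^0)$ over $\bZ_p$ in the Hecke eigenspace of $\Pi$ and a number $\Omega\in\bC_p^*$ such that the following holds for all $Q$.
\medskip

\noi (a) A translate $\mu_Q$ of $\Omega\cdot\mu_{\Phi_0,Q}$ satisfies
\[
\int\chi\,d\mu_Q=\prod_{v\mid p\ \mathrm{or}\ v\in Q}e_v(\chi_v)\cdot L(E/k,\chi,1)
\]
for all characters $\chi$ of $\cC_Q$ of finite order.
\medskip

\noi (b) On the maximal quotient of $\cC_Q$ unramified at $S_k$ there is an $\Omega\bZ_p$-valued measure $\mu_Q^*$ that satisfies the same formula with the factors at $S_k$ omitted.
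\end{prop}

\begin{proof}
This is the usual computation; see \cite[\S4]{spiess1} and \cite{bg} for $k=F$ and \cite{deppe} for fields with complex places. The map from the smooth representation $M(\xi^0)$ onto $\Pi_f$ attaches to each vector a rapidly decreasing harmonic $d$-form. If $k=F$ we choose its signs at infinity to match the trivial character. Integration of these forms gives a class in the $\Pi$-part of $\bH^d(\xi^0)\otimes\bC_p$. By Lemma \ref{lem:coh} (b) that space is the sum of $2^{r_1}$ eigenlines for $G(k)/G(k)_+$, each defined over $\bQ_p$. So the class is a multiple of an integral class $\Phi_0$.

Up to a nonzero constant, the cap product with $\chi\cdot\eta$ is the Hecke integral against $\chi$ of the cusp form attached to $\delta(\chi1_{\widehat{\cO}_k^*})$. It factors into local zeta integrals. The archimedean ones are nonzero and independent of $\chi$ and $Q$. The finite ones give the stated product, up to a constant and the value of $\chi$ at a fixed idele, both due to the conductor of the global additive character. A translation removes that value. For (b) we use at $v\in S_k$ the map $C_c(k_v^*/\cO_v^*,\bZ_p)\to I(1)$ with $1_{\cO_v^*}\mapsto\beta_v^0$, and note that $Z_v(\beta_v^0,\chi)=1$ for unramified $\chi$.
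\end{proof}

\subsection{Infinitesimal deformations}

We use the following facts about the nearly ordinary Hida family with trivial central character through $E/F$. There exist a valuation ring $\cO$ of a $p$-adic field, an $\cO$-flat coefficient ring $\bI$ which is a domain, characters $\xi_{\fp}:F_{\fp}^*\to\bI^*$ for $\fp\mid p$, a system of Hecke eigenvalues in $\bI$ and a homomorphism $x_0:\bI\to\cO$ with these properties.
\begin{itemize}
\item[(i)] At $x_0$ the data specialize to $\xi^0_{\fp}$ and to the Hecke eigenvalues of $E$.
\item[(ii)] At a Zariski dense set of points $x$ the characters become classical and the eigenvalues become those of a cuspidal representation $\pi_x$ of $\PGL_2(\bA_F)$ of the corresponding weight. Its component at $\fp\mid p$ is a quotient of $I(\xi_{\fp,x}^{\sm})$. At the other primes its inertial type and monodromy are those of $E$.
\item[(iii)] The logarithmic derivatives of the $\xi_{\fp}$ along a tangent vector at $x_0$ are homomorphisms $\kappa_{\fp}:F_{\fp}^*\to\cO[1/p]$. Their restrictions to the unit groups can be prescribed arbitrarily.
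\item[(iv)] We have $\kappa_{\fp}(q_{\fp})=0$ for $\fp\in S$.
\end{itemize}
For (i) and (ii) see \cite{hida1,hida2}, and \cite{saha} for the monodromy. Statement (iii) expresses that the family is \'etale over weight space at $x_0$ (see also \cite{bdj}). Statement (iv) is the relation of Greenberg and Stevens: the Kummer class of $q_{\fp}$ deforms with the Galois representation, so its cup product with $\kappa_{\fp}$ vanishes (\cite{gs}, \cite{hida3}, \cite{gr}).

Let $\cO[\vep]$ be the ring of dual numbers. The next result is needed for $k=K$ as well as for $k=F$.

\begin{prop}
\label{prop:def}
Let $v\in S_k$ and let $\kappa\in\Hom(k_v^*,\bZ_p)$ with $\kappa(q_v)=0$. There exist nonzero $b,c\in\cO$, a deformation $\widetilde{\xi}$ of $\xi^0$ to $\cO[\vep]$ with $\widetilde{\xi}_v=1+b\kappa\vep$, and a class $\Phi\in\bH^d(\widetilde{\xi})$ that reduces to $c\,\Phi_0$.
\end{prop}

\begin{proof}
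Put $\xi_w=\xi_{\fp}$ for $w\mid\fp$ and consider the complex $C^{\bullet}(\xi)$ over $\bI$. The Hecke eigenvalues of the base change of $\pi_x$ to $k$ are the specializations of a system $\tau$ with values in $\bI$. For $x$ outside a proper closed subset this base change is cuspidal. Indeed, if $k=K$ it suffices that $a_{\fl}(\pi_x)\ne0$ for one fixed inert prime $\fl$ with $a_{\fl}(E)\ne0$. By (ii) the base change has prime-to-$p$ conductor $\fn$.

Over a dense open subset of $\Spec\bI[1/p]$ the module $\bH^d(\xi)$ is locally free and commutes with base change, and the generalized $\tau$-eigenspace in its fibres has constant dimension. By Lemma \ref{lem:coh} (b) this dimension is $2^{r_1}$.

Let $A$ be the completed local ring of $\bI[1/p]$ at $x_0$. The complex $C^{\bullet}(\xi)\otimes_{\bI}A$ is perfect. The Hecke operators generate a finite commutative $A$-algebra of endomorphisms of it in the derived category. Let $N^{\bullet}$ be a minimal free complex representing the summand that belongs to $\Pi$. Lemma \ref{lem:coh} (b) at $x_0$ shows that $N^i=0$ for $i<d$ and that $N^d$ has rank $2^{r_1}$. The generic $\tau$-eigenspace lies in this summand, so $H^d(N^{\bullet})$ has rank at least $2^{r_1}$. Hence the differential $N^d\to N^{d+1}$ vanishes, and $\Phi_0$ lifts to $\bH^d(\xi)\otimes_{\bI}A$. Therefore a nonzero multiple of $\Phi_0$ lifts to $\bH^d(\xi)$.

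By (iii) and (iv) there is a tangent vector with $\kappa_{\fp}=\kappa$ for the prime $\fp$ below $v$. A nonzero multiple of it defines a homomorphism $\bI\to\cO[\vep]$, along which we specialize the lift.
\end{proof}

\begin{lemma}
\label{lem:zero}
Let $R$ be finite, let $\Phi\in\bH^d(\xi)$ and let $v\mid p$. Let $g:\cC_Q\to R$ be a locally constant function that transforms under $k_v^*$ by $\xi_v^{-1}$ or by $\xi_v$. Then $\mu_{\Phi,Q}(g)=0$.
\end{lemma}

\begin{proof}
Consider the first case. The formula for $\delta_v$ extends to the functions $\xi_v^{-1}1_{t\cO_v\setminus\{0\}}$, which it maps to $\xi_v(x_2)^21_{t\cO_v}(z)$. So there is a $k_+^*$-equivariant map
\[
j:C_c(\bA_f^*/\widehat{\cO}_k^*,\bZ)\lra M(\xi),\qquad 1_{t\cO_v^*}\otimes\phi^v\longmapsto\delta\bigl(g\cdot(1_{t\cO_v\setminus\{0\}}\otimes\phi^v)\bigr).
\]
It satisfies $\delta(g\phi)=j((1-\varpi_v)\phi)$ for all $\phi$. Since $(1-\varpi_v)\eta=0$ the cap product vanishes. In the second case we use the sets $\{z:|z|\ge|t|\}$ and $\varpi_v^{-1}$.
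\end{proof}

\begin{prop}
\label{prop:van}
Let $v$ and $\kappa$ be as in Prop.\ \ref{prop:def}. There exists a nonzero $c'\in\bZ_p$ such that the following holds for all $Q$ and $j$. Let $g:\cC_Q\to\bZ/p^j$ be a locally constant function invariant under $k_v^*$, and let $\widetilde{\kappa}:\cC_Q\to\bZ/p^j$ be a homomorphism that restricts to $\kappa$ on $k_v^*$. Then
\[
\mu_{\Phi_0,Q}(g)=0\qquad\mbox{and}\qquad c'\cdot\mu_{\Phi_0,Q}(g\widetilde{\kappa})=0 .
\]
\end{prop}

\begin{proof}
The first equality is Lemma \ref{lem:zero}, since $\xi^0_v=1$. For $\Phi$ as in Prop.\ \ref{prop:def} the lemma gives $\mu_{\Phi,Q}(g(1\pm b\widetilde{\kappa}\vep))=0$ in $(\cO/p^j)[\vep]$. The difference of these two equations is $2bc\,\vep\,\mu_{\Phi_0,Q}(g\widetilde{\kappa})=0$.
\end{proof}

\section{Auxiliary primes and the shape of the leading term}
\label{sec:aux}

\subsection{Characters with prescribed local components}

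We fix a CM quadratic extension $K/F$ in which all primes above $p$ split. Let $c$ be its complex conjugation, $\Nm$ its norm and $E'/F$ the corresponding quadratic twist of $E$. Let $\Sigma$ be a finite set of primes of $F$ that contains the primes above $p$, the bad primes of $E$, the primes ramified in $K$ and at least one prime not above $p$. We assume that the primes above $\Sigma$ generate the class group of $K$. For $\fp\in S$ we choose a prime $v(\fp)$ of $K$ above $\fp$. Let $\cU_{\fp}$ be the maximal torsionfree quotient of the pro-$p$ completion of $F_{\fp}^*$, and put
\[
\cU=\prod_{\fp\in S}\cU_{\fp},\qquad G_n=\cU/\cU^{p^n}.
\]

\begin{lemma}
\label{lem:aux}
There exist an integer $b$ and, for every $n\ge1$, a set $Q_n=\{\fq_{1,n},\ldots,\fq_{b,n}\}$ of primes of $F$ and a homomorphism $\Psi_n:\bA_K^*/K^*\to G_n$ with the following properties.

\noi (i) The primes in $Q_n$ lie outside $\Sigma$ and split in $K$, and $\Psi_n$ is unramified outside $\Sigma\cup Q_n$.

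\noi (ii) On $K_{v(\fp)}^*=F_{\fp}^*$ the homomorphism $\Psi_n$ is the natural map, for every $\fp\in S$. It is trivial on $K_w^*$ for all other $w$ above $\Sigma$.

\noi (iii) For $n\to\infty$ we have $\Nm\fq_{i,n}\to1$ and $a_{\fq_{i,n}}\to t_i$ in $\bZ_p$, with $t_i\ne2$.
\end{lemma}

\begin{proof}
Let $\gamma_1,\ldots,\gamma_b$ be a basis of the $\Sigma$-units of $K$ modulo torsion and put $K_{\infty}=K(\mu_{p^{\infty}})$. As $p$ is odd, the kernel of $K^*/K^{*p}\to K_{\infty}^*/K_{\infty}^{*p}$ is generated by roots of unity. Hence the Kummer map $\Gal(\overline{K}/K_{\infty})\to\bZ_p(1)^b$ defined by the $\gamma_i$ is surjective. Its kernel contains the second derived subgroup of $\Gal(\overline K/K)$, so by Serre's open image theorem it has open image in $\SL(T_pE)$. We can therefore choose elements $\sigma_i\in\Gal(\overline{K}/K_{\infty})$ that map to a basis of $\bZ_p(1)^b$ and whose traces $t_i$ on $T_pE$ are different from $2$.

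Let $p^a$ be the number of $p$-power roots of unity in $K$. Choose primes $w_i$ of $K$ of degree one, with distinct residue characteristics prime to $\Sigma$, whose Frobenius elements in
\[
K(E[p^{n+a}],\gamma_1^{1/p^n},\ldots,\gamma_b^{1/p^n})
\]
are the $\sigma_i$. Let $\fq_{i,n}$ be the prime below $w_i$. Then (iii) holds. The kernel of $\cO_{K,\Sigma}^*\to\prod_i\bF_{w_i}^*/\bF_{w_i}^{*p^n}$ is generated by the roots of unity and the $p^n$-th powers. It is killed by the homomorphism $\prod_{w\mid\Sigma}K_w^*\to G_n$ prescribed in (ii). So this homomorphism has an extension to $\prod_{w\mid\Sigma\infty}K_w^*\times\prod_{w\nmid\Sigma\infty}\cO_w^*$ that is trivial on $\cO_{K,\Sigma}^*$ and whose only further nontrivial components are at the $w_i$. By the choice of $\Sigma$ it defines a homomorphism on $\bA_K^*/K^*$.
\end{proof}

We put $\rho=\prod_i(t_i-2)\ne0$. We also fix a nonprincipal ultrafilter on the set of indices $n$. From now on all limits over $n$ are taken along it.

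\subsection{The limit measures}

Put $\cW_K=\cU\times\cU\times\Gamma_K$ and $\cW_F=\cU\times\Gamma_F$. Consider the measure of Prop.\ \ref{prop:int} (a) for $E/K$ and the set of all primes above $Q_n$. We push it forward to $G_n\times G_n\times\Gamma_K$ along $\Psi_n$, $\Psi_n\circ c$ and the projection. The values of these measures lie in a fixed compact set $\Omega\bZ_p$, so they converge to a bounded measure $\theta_K$ on $\cW_K$. In the same way $E/F$ and $E'/F$ give measures $\theta_F$ and $\theta'_F$ on $\cW_F$, by using the restriction of $\Psi_n$ to $\bA_F^*$.

Put $X_k=\Hom(\cW_k,\bC_p)$. A bounded measure $\theta$ on $\cW_k$ defines a power series $\theta(x)=\int\exp(x)\,d\theta$ on $X_k$. We write $\theta^{(j)}$ for its homogeneous part of degree $j$. Complex conjugation acts on $\cW_K$ by exchanging the two copies of $\cU$ and by its natural action on $\Gamma_K$. There is also a norm map $\cW_K\to\cW_F$, $(u,u',\gamma)\mapsto(uu',\Nm\gamma)$. Since the primes above $p$ and the primes in $Q_n$ split in $K$, the interpolation formulas give
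\begin{equation}
\label{fact}
\theta_K(x\circ c)=\theta_K(x)\quad(x\in X_K),\qquad\theta_K(x\circ\Nm)=\theta_F(x)\,\theta'_F(x)\quad(x\in X_F).
\end{equation}
They also show that the image of $\mu_Q$ on $\Gamma_k$ is $\mu\cdot\prod_{v\in Q}(a_v[\varpi_v]-[\varpi_v]^2-1)$. Hence for $l\in\Hom(\Gamma_k,\bZ_p)\subseteq X_k$
\begin{equation}
\label{recover}
\theta_k(s\,l)=\bigl(\rho^{[k:F]}+O(s)\bigr)\,L_p(E/k,l;s).
\end{equation}

For $v\in S_k$ there is a natural map $k_v^*\to\cW_k$, by Lemma \ref{lem:aux} (ii). We denote the restriction of $x\in X_k$ along it by $x_v$, and we put
\[
\ell_v(x)=x_v(q_v)/m_v,\qquad x_v^0=x_v|_{\cO_v^*}.
\]
The map $X_k\to\bigoplus_{v\in S_k}\Hom(k_v^*,\bC_p)$ is surjective. So the $\ell_v$ and the coordinates of the $x_v^0$ form part of a system of coordinates on $X_k$. This is the reason for introducing the auxiliary primes.

\begin{prop}
\label{prop:shape}
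Put $N=\#S_k$. We have $\theta_k^{(j)}=0$ for $j<N$ and
\begin{align}
\theta_k^{(N)}(x)&=(e\rho)^{[k:F]}\,L(E/k,1)\prod_{v\in S_k}\ell_v(x),\label{shape0}\\
\theta_k^{(N+1)}(x)&=\lambda(x)\prod_{v\in S_k}\ell_v(x)-\sum_{v\in S_k}B_v(x_v^0,x_v^0)\prod_{w\ne v}\ell_w(x),\label{shape1}
\end{align}
for a unique linear form $\lambda$ on $X_k$ and unique symmetric bilinear forms $B_v$ on $\Hom(\cO_v^*,\bC_p)$. The same holds for $\theta'_F$, with $E'$ in place of $E$.
\end{prop}

\begin{proof}
Fix $v\in S_k$. Let $x,x'\in\Hom(\cW_k,\bZ_p)$ with $x_v=0$ and $\ell_v(x')=0$. Modulo any power of $p$ they define homomorphisms on $\cC_{Q_n}$ for large $n$. Prop.\ \ref{prop:van} applies to them with a constant independent of $n$, and its conclusion is not affected by a translation of the measure. In the limit we obtain
\[
\int x^j\,d\theta_k=\int x^jx'\,d\theta_k=0\qquad\mbox{for all }j\ge0 .
\]
Thus every monomial of $\theta_k(x)$ is divisible by $\ell_v$ or has degree at least $2$ in $x_v^0$. This holds for every $v$. Hence there are no monomials of degree $<N$, the part of degree $N$ is a multiple of $\prod\ell_v$, and the part of degree $N+1$ has the form \eqref{shape1}. The summands in \eqref{shape1} involve distinct monomials, so they are unique.

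To find the constant in \eqref{shape0} we restrict to those $x$ that vanish on $\Gamma_k$ and satisfy $x_v^0=0$ for all $v$. Then $\ell_v(x)=x_v(\varpi_v)$. By Prop.\ \ref{prop:int} (b) and \eqref{ev} we have
\[
\theta_k(x)=\prod_v\bigl(1-\exp(-\ell_v(x))\bigr)\cdot\theta^*(x),
\]
where $\theta^*$ is the limit of the measures $\mu^*_{Q_n}$. Its total mass is $(e\rho)^{[k:F]}L(E/k,1)$.
\end{proof}

\begin{remark}
Formulas \eqref{recover} and \eqref{shape0} for $k=F$ give back the theorem of Spie{\ss} in analytic rank zero.
\end{remark}

\section{Heegner classes}
\label{sec:heeg}

In this section we assume that $L(E,s)$ has a simple zero at $s=1$ and that $L(E',1)\ne0$. By the theorem of Gross, Zagier and Kolyvagin over totally real fields (\cite{zhang}, \cite{yzz}, \cite{nek2}) the space $E(K)\otimes\bQ=E(F)\otimes\bQ$ has dimension one and the Tate--Shafarevich group of $E/K$ is finite. We fix $l\in\Hom(\Gamma_F,\bZ_p)$ and abbreviate $h=h_{l\circ\Nm}$.

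\subsection{The Gross--Zagier formulas}

Put $\Psi_n^-=\Psi_n/(\Psi_n\circ c)$. This homomorphism is surjective and trivial on $\bA_F^*$. Let $H_n/K$ be the ring class extension that it cuts out, so $\Gal(H_n/K)=G_n$. The primes above $\Sigma\setminus S$ split completely in $H_n$. A character $\chi$ of $G_n$ is trivial at every place of $F$ that does not split in $K$. Hence the local root numbers of $L(E/K,\chi,s)$ do not depend on $\chi$, and $L(E/K,\chi,1)=0$.

Let $\bB$ be the incoherent quaternion algebra determined by these root numbers. Let $\pi$ be the representation of $\bB_f^*$ on the $\bQ$-vector space of parametrizations of $E$ by the associated tower of Shimura curves \cite{yzz}. We fix a CM point $\zeta$ of the tower. For $f\in\pi\otimes\bC_p$ we put
\[
P(f,\chi)=\int_{\Gal(K^{\mathrm{ab}}/K)}\chi(\sigma)f(\zeta)^{\sigma}\,d\sigma\ \in\ E(K^{\mathrm{ab}})\otimes\bC_p ,
\]
where the Galois group has volume $1$. We have $P(tf,\chi)=\chi(t)^{-1}P(f,\chi)$ for finite ideles $t$ of $K$. For a finite place $w$ of $F$ let $\alpha_w(f_1,f_2,\chi)$ be the normalized integral of the matrix coefficient against $\chi$ over $K_w^*/F_w^*$. If $w$ splits in $K$ we identify this torus with $\ba(F_w^*)$. Since $\chi$ has odd order, we then have
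\begin{equation}
\label{split}
\alpha_w(f_1,f_2,\chi)=c_w\,Z_w(f_1,\chi_w)\,Z_w(f_2,\chi_w^{-1}),
\end{equation}
with $c_w\ne 0$ independent of $f_1$, $f_2$ and $\chi$. This follows by writing the invariant pairing in the Kirillov model.

Let $L_p(\chi,\cdot)$ be the measure on $\Gamma_F$ whose value at a character $\omega$ of finite order is $\prod_{v\mid p}e_v(\chi'_v)\cdot L(E/K,\chi',1)$, where $\chi'=\chi\cdot(\omega\circ\Nm)$. Let $L_p'(\chi)$ be its derivative along $\exp(s\,l)$ at $s=0$.

\begin{theorem}[Yuan--Zhang--Zhang, Disegni]
\label{thm:gz}
There is a constant $C_0\ne0$ such that for all $n$, all characters $\chi$ of $G_n$ and all pure tensors $f_1,f_2\in\pi\otimes\bC_p$
\[
\hat h_K\bigl(P(f_1,\chi),P(f_2,\chi^{-1})\bigr)=C_0\,L'(E/K,\chi,1)\prod_w\alpha_w(f_1,f_2,\chi).
\]
If $e_v(\chi_v)\ne0$ for all $v\mid p$, then with the same constant
\[
\prod_{v\mid p}e_v(\chi_v)\cdot h\bigl(P(f_1,\chi),P(f_2,\chi^{-1})\bigr)=C_0\,L_p'(\chi)\prod_w\alpha_w(f_1,f_2,\chi).
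\]
Here $h$ is the canonical $p$-adic height on the $\chi^{\pm1}$-parts, and both heights are normalized relative to $K$.
\end{theorem}

The first formula is \cite[Thm.\ 1.2]{yzz}. The second is \cite[Thm.\ B]{dis3}.\footnote{It was first stated for split primes in \cite[Thm.\ B]{dis1}. That statement is corrected by a factor $2$ in \cite{dis2}, where the normalizations are compared. For multiplicative reduction one has to use \cite{dis3}.}

Choose a pure tensor $f^0\in\pi$ such that $\prod_w\alpha_w(f^0,f^0,1)\ne0$. By \eqref{split} we may assume that $f^0_w=\beta_w^0$ for $w\in S$, and that for $w\notin\Sigma$ it is the spherical vector for a maximal order containing $\cO_{K,w}$. Put $P=P(f^0,1)$ and $C=C_0\prod_w\alpha_w(f^0,f^0,1)$. Then
\begin{equation}
\label{gzinf}
\hat h_K(P,P)=C\,L'(E/K,1),
\end{equation}
so $P$ is a basis of $E(F)\otimes\bQ$.

For a character $\chi$ of $G_n$ let $f_{\chi}$ be obtained from $f^0$ by replacing the components at $w\in S\cup Q_n$ with $\delta_w(\chi_w1_{\cO_w^*})$. Let $f^*_{\chi}$ be obtained by replacing only those at $Q_n$. Suppose that $\chi$ is nontrivial on every $\cU_{\fp}$. The components of $\chi$ at the two primes above $w$ are $\chi_w$ and $\chi_w^{-1}$. So Theorem \ref{thm:gz}, formula \eqref{split} and the definition of $e_v$ give
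\begin{equation}
\label{gzp}
e^2\,h\bigl(P(f_{\chi},\chi),P(f_{\chi^{-1}},\chi^{-1})\bigr)=C\int\chi\cdot(l\circ\Nm)\,d\mu_{Q_n}.
\end{equation}
Here $\mu_{Q_n}$ is the measure for $E/K$. The derivatives of the factors at $Q_n$ do not contribute because $L(E/K,\chi,1)=0$.

\subsection{Selmer complexes}

Put $T=T_pE$. For $v\mid p$ let $T_v^+\subseteq T$ be the ordinary line and $T_v^-=T/T_v^+$, so $T_v^+=\bZ_p(1)$ for $v\in S_K$. Put $\Lambda=\bZ_p[\![\cU]\!]$ and let $I$ be its augmentation ideal. Let $\mathfrak G_n$ be the Galois group of the maximal extension of $K$ unramified outside $\Sigma\cup Q_n$. For a finitely generated $\bZ_p[G_n]$-module $A$ we let $\mathfrak G_n$ act on $A$ through $(\Psi_n^-)^{\pm1}$, and we denote by $H^i_{n,\pm}(A)$ the cohomology of the Selmer complex
\[
\Cone\Bigl(C^{\bullet}(\mathfrak G_n,T\otimes A)\oplus\bigoplus_{v\mid p}C^{\bullet}(K_v,T_v^+\otimes A)\lra\bigoplus_{v\mid\Sigma\cup Q_n}C^{\bullet}(K_v,T\otimes A)\Bigr)[-1].
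\]
The local conditions are isotropic for the Weil pairing. So the Bockstein map for $l\circ\Nm$ and the cup product define pairings
\begin{equation}
\label{pair}
\langle\ ,\ \rangle:H^1_{n,+}(A)\times H^1_{n,-}(A')\lra A\otimes_{\Lambda}A'
\end{equation}
which are functorial in $A$ and $A'$ \cite[\S11.1]{nek1}.

If $A$ is the coefficient ring of a character of $G_n$, the local complexes at $v\nmid p$ become acyclic after inverting $p$. Hence $H^1_{n,\pm}(A)[1/p]$ is the extended Selmer group of Nekov\'a\v{r}. For the trivial character it is $E^{\dagger}(K)\otimes\bQ_p$. For a character that is nontrivial on every $\cU_{\fp}$ it is the Bloch--Kato Selmer group. In both cases \eqref{pair} is the pairing $h$ up to a universal sign \cite[\S\S11.3--11.4]{nek1}. We normalize \eqref{pair} so that this sign is $+$.

A finite $\Lambda$-module $A$ is a $\bZ_p[G_n]$-module for large $n$. We let $H^i_{\pm}(A)$ be the ultraproduct of the groups $H^i_{n,\pm}(A)$. For a finitely generated $\Lambda$-module we take the inverse limit over its finite quotients. The pairings \eqref{pair} pass to these limits.

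\begin{lemma}
\label{lem:sel}
(a) The functor $H^1_{\pm}$ is left exact on finitely generated $\Lambda$-modules.
\medskip

\noi (b) There is an isomorphism $H^1_{\pm}(\bZ_p)[1/p]\cong E^{\dagger}(K)\otimes\bQ_p$ under which $\langle\ ,\ \rangle$ becomes $h$.
\medskip

\noi (c) For $v\in S_K$ there are functorial maps $H^1_{\pm}(A)\to H^1(K_v,A(1))$. For $A=\bZ_p$ this map sends an element of $E^{\dagger}(K)$ to the Kummer class of its component $u_v$.
\end{lemma}

\begin{proof}
For $A=\bZ/p^j$ the Selmer complex maps to the one formed without the primes $Q_n$, compatibly with the pairings. The cone of this map is $\bigoplus_{v\mid Q_n}R\Gamma(\bF_v,T/p^j)$. The orders of its cohomology groups are at most the $p$-part of $\prod_v\#E(\bF_v)$. By Lemma \ref{lem:aux} (iii) this is bounded independently of $n$ and $j$, which proves (b).

By d\'evissage the order of $H^i_{n,\pm}(A)$ is bounded in $n$ for every finite $A$, so $H^i_{\pm}(A)$ is finite. By the Artin--Rees Lemma the long exact sequences therefore persist for finitely generated modules. We have $H^0_{\pm}=0$, because $\Sigma$ contains a prime not above $p$. This proves (a).

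The maps in (c) are the projections onto the local conditions. Their targets do not depend on $n$, by Lemma \ref{lem:aux} (ii).
\end{proof}

\subsection{The limit classes and their leading terms}

Put $Y=\Hom(\cU,\bC_p)$. We view bounded measures on $\cU$ as power series on $Y$, and we embed $Y$ into $X_K$ by $y\mapsto y^-=(y,-y,0)$. For $y\in Y$ let $y_{\fp}$ be its restriction to $F_{\fp}^*$ and put $\ell_{\fp}(y)=y_{\fp}(q_{\fp})/m_{\fp}$. Define
\[
\partial\theta(y)=\frac{d}{ds}\,\theta_K(y^-+s\,l\circ\Nm)\Big|_{s=0}.
\]
This is the limit of the images of $(l\circ\Nm)\cdot\mu_{Q_n}$ under $\Psi_n^-$. Let $\Lambda^{\ur}$ and $G_n^{\ur}$ be the quotients of $\Lambda$ and $G_n$ obtained by dividing $\cU$ by the local units.

\begin{prop}
\label{prop:class}
There exist $\omega_{\pm}\in\Lambda$ with $\omega_{\pm}(0)\ne0$ and classes $z_{\pm}\in H^1_{\pm}(\Lambda)$ and $z^*_{\pm}\in H^1_{\pm}(\Lambda^{\ur})$ with the following properties.
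\medskip

\noi (a) $e^2\,\langle z_+,z_-\rangle=C\,\omega_+\omega_-\,\partial\theta$.
\medskip

\noi (b) The image of $z_{\pm}$ in $H^1_{\pm}(\Lambda^{\ur})$ is $\prod_{\fp\in S}(1-[\varpi_{\fp}]^{\mp1})\cdot z^*_{\pm}$.
\medskip

\noi (c) The image of $z^*_{\pm}$ in $E(K)\otimes\bQ_p$ is $\omega_{\pm}(0)\,\rho\,P$.
\end{prop}

\begin{proof}
{\it Points.} We first show that there are an integer $N_0\ne0$, independent of $n$, and points $P_n\in E(H_n)$ with
\begin{equation}
\label{pn}
\sum_{\sigma\in G_n}\chi(\sigma)P_n^{\sigma}=N_0\,P(f_{\chi},\chi)\qquad\mbox{for all characters $\chi$ of $G_n$.}
\end{equation}
For $w\in S$ choose an open subgroup $V_w\subseteq\cO_w^*$ that maps trivially to $G_n$. For $w\in Q_n$ put $V_w=1+\varpi_w\cO_w$. Let $f_n$ be obtained from $f^0$ by replacing the components at these places with $\delta_w(1_{V_w})$, and put $i_n=\prod_w[\cO_w^*:V_w]$. Then $P(f_{\chi},\chi)=i_nP(f_n,\chi)$.

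The vector $f_n$ is an integral linear combination of translates of $f^0$. Since a fixed multiple of $f^0$ is a morphism to $E$, the denominators of the points $f_n(\zeta)$ are bounded. Fix a small enough compact open subgroup of $\prod_{w\in\Sigma\setminus S}K_w^*/F_w^*$ that stabilizes $f^0$. Together with the $V_w$ and the unit groups at the remaining places it defines a ring class field $H'_n\supseteq H_n$. Its degree over $K$ is a constant multiple of $i_n$, and $f_n(\zeta)$ is defined over it modulo torsion. The torsion subgroup of $E(K^{\mathrm{ab}})$ is finite, as $E$ has no complex multiplication. So we may take for $P_n$ the trace to $H_n$ of a fixed multiple of $f_n(\zeta)$.

In the same way we get points $P_n^*$ that satisfy \eqref{pn} with $G_n^{\ur}$ and $f^*_{\chi}$. By \eqref{rel} we have
\begin{equation}
\label{pn2}
P(f_{\chi},\chi)=\prod_{\fp\in S}(1-\chi(\varpi_{\fp})^{-1})\,P(f^*_{\chi},\chi),\qquad P(f_1^*,1)=\prod_{\fq\in Q_n}(a_{\fq}-2)\cdot P
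\end{equation}
for characters $\chi$ of $G_n^{\ur}$. These give trace relations between $P_n$, $P_n^*$ and $P$ modulo torsion. After replacing $N_0$ by a fixed multiple we may assume that they hold exactly.

{\it Local conditions.} By Shapiro's Lemma the Kummer class of $P_n$ defines an element of $H^1(\mathfrak G_n,T\otimes\bZ_p[G_n])$, for each of the two actions. At $v\in S_K$ it comes from $T_v^+$, by Tate's uniformization. The other primes above $\Sigma$ split completely in $H_n$, so there it satisfies the local condition after multiplication by a fixed power of $p$. We include this power in $N_0$.

Now let $v$ lie above $Q_n$. The inertia cohomology of $T\otimes\bZ_p[G_n]$ in degree one is torsionfree, and it has no Frobenius invariants because of weights. So $H^1(K_v,T\otimes\bZ_p[G_n])$ consists of unramified classes. It is therefore killed by $1-a_vg_v+\Nm v\,g_v^2$, where $g_v\in G_n$ gives the action of a Frobenius element. Let $\omega_{n,\pm}$ be $N_0$ times the product of these elements. By Lemma \ref{lem:aux} (iii) the limit $\omega_{\pm}\in\Lambda$ has nonzero augmentation. Thus $\omega_{n,\pm}/N_0$ times the Kummer class lifts to a class $z_{n,\pm}\in H^1_{n,\pm}(\bZ_p[G_n])$. Similarly $P_n^*$ gives $z^*_{n,\pm}$. We let $z_{\pm}$ and $z^*_{\pm}$ be the limits.

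{\it Verification.} Statement (c) follows from \eqref{pn2}. At level $n$ the two sides of (b) have the same image in Galois cohomology, again by \eqref{pn2}. So their difference comes from the groups $H^0(K_v,T_v^-\otimes\bZ_p[G_n^{\ur}])$ for $v\mid p$ and $H^0(K_v,T\otimes\bZ_p[G_n^{\ur}])$ for $v\nmid p$. These vanish unless $v\in S_K$. In that case they consist of multiples of the norm element of a cyclic group of order $p^n$. This element maps to zero in any given finite quotient of $\Lambda^{\ur}$ if $n$ is large, which proves (b).

By \eqref{gzp} the two sides of (a) at level $n$ agree at every character that is nontrivial on all $\cU_{\fp}$. So they agree after multiplication by $\prod_{\fp}([\varpi_{\fp}]-1)$. In the limit this factor can be cancelled, since the bounded measures on $\cU$ form a domain.
\end{proof}

Let $\wP\in E^{\dagger}(F)\otimes\bQ$ be the lift of $P$ whose components $u_{\fp}$ lie in $\cO_{\fp}^*\otimes\bQ$. They are nontrivial because $P$ has infinite order. The space $E^{\dagger}(K)\otimes\bQ_p$ has the basis $\wP$, $q_v$ ($v\in S_K$). Since $I^j/I^{j+1}=\Sym^j\cU$, Lemma \ref{lem:sel} (b) allows us to view an element of $H^1_{\pm}(I^j/I^{j+1})[1/p]$ as a homogeneous polynomial map $Y\to E^{\dagger}(K)\otimes\bC_p$ of degree $j$.

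\begin{prop}
\label{prop:lead}
The class $z_{\pm}$ lies in $H^1_{\pm}(I^r)[1/p]$. Its image in $H^1_{\pm}(I^r/I^{r+1})[1/p]$ is
\[
y\ \longmapsto\ (\pm1)^r\,\omega_{\pm}(0)\,\rho\prod_{\fp\in S}\ell_{\fp}(y)\cdot\Bigl(\wP-\sum_{\fp\in S}\frac{y_{\fp}(u_{\fp})}{y_{\fp}(q_{\fp})}\sum_{v\mid\fp}q_v\Bigr).
\]
\end{prop}

\begin{proof}
Suppose that $z_{\pm}\in H^1_{\pm}(I^j)[1/p]$, and write its image in $H^1_{\pm}(I^j/I^{j+1})[1/p]$ as
\[
\gamma(y)\wP+\sum_v\gamma_v(y)q_v
\]
with homogeneous polynomials $\gamma$, $\gamma_v$ of degree $j$. Let $v$ lie above $\fp\in S$. By Lemma \ref{lem:sel} (c) the class $\gamma\cdot u_{\fp}+\gamma_v\cdot q_{\fp}$ in $H^1(K_v,(I^j/I^{j+1})(1))[1/p]$ lifts to the coefficients $I^j/I^{j+2}$. So it is killed by the connecting map to $H^2(K_v,(I^{j+1}/I^{j+2})(1))=\Sym^{j+1}\cU$. Up to sign this map is the cup product with the natural homomorphism $K_v^*\to\cU$. Local class field theory therefore gives
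\begin{equation}
\label{lcft}
\gamma(y)\,y_{\fp}(u_{\fp})+\gamma_v(y)\,y_{\fp}(q_{\fp})=0 .
\end{equation}
The $2r$ linear forms $y_{\fp}(u_{\fp})$ and $y_{\fp}(q_{\fp})$ are independent. Hence $\gamma$ is divisible by $\prod_{\fp}\ell_{\fp}$, and $\gamma$ determines the $\gamma_v$.

If $j<r$ it follows that $\gamma$ and all $\gamma_v$ vanish. Then $z_{\pm}\in H^1_{\pm}(I^{j+1})[1/p]$ by Lemma \ref{lem:sel} (a). So we may take $j=r$, and then $\gamma$ is a constant multiple of $\prod\ell_{\fp}$. To find the constant we restrict to those $y$ that vanish on the local units. For these $\ell_{\fp}(y)=y(\varpi_{\fp})$. By Prop.\ \ref{prop:class} (b) and (c) the constant is $(\pm1)^r\omega_{\pm}(0)\rho$. Now \eqref{lcft} gives the assertion.
\end{proof}

\section{The leading term formulas}
\label{sec:main}

\subsection{Comparison of the two sides}

We keep the assumptions of section \ref{sec:heeg}. Since $L(E/K,1)=0$, the power series $\theta_K$ has no terms of degree $\le 2r$, and its part of degree $2r+1$ is given by \eqref{shape1}. By \eqref{fact} and uniqueness, the form $\lambda$ is invariant under complex conjugation and $B_v$ depends only on the prime $\fp$ below $v$. We write $B_{\fp}(y,y')$ for its value on the restrictions to $\cO_{\fp}^*$ of $y,y'\in\Hom(F_{\fp}^*,\bC_p)$. Put
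\[
B_{\fp}^0(y,y')=\frac{y(u_{\fp})\,y'(u_{\fp})}{m_{\fp}},\qquad A_0=(e\rho)^2\,\frac{L'(E/K,1)}{\hat h_K(P,P)}.
\]

\begin{prop}
\label{prop:comp}
For every $l\in\Hom(\Gamma_F,\bZ_p)$ and every $\fp\in S$ we have
\[
\lambda(l\circ\Nm)=A_0\,h_{l\circ\Nm}(\wP,\wP),\qquad B_{\fp}(\,\cdot\,,l_{\fp})=A_0\,B^0_{\fp}(\,\cdot\,,l_{\fp}).
\]
If $\sL_{\fp}\ne0$ then $B_{\fp}=A_0B_{\fp}^0$.
\end{prop}

\begin{proof}
We compute the part of degree $2r$ of $\partial\theta(y)$ in two ways. Abbreviate $\ell_{\fp}=\ell_{\fp}(y)$ and $L_{\fp}=l_{\fp}(q_{\fp})/m_{\fp}$. We have $\lambda(y^-)=0$. The components of $x=y^-+s\,l\circ\Nm$ above $\fp$ are $\pm y_{\fp}+s\,l_{\fp}$. So \eqref{shape1} at $x$ is the product of $\prod_{\fp}(s^2L_{\fp}^2-\ell_{\fp}^2)$ and
\[
s\,\lambda(l\circ\Nm)-\sum_{\fp}\sum_{\pm}\frac{B_{\fp}(\pm y_{\fp}+s\,l_{\fp},\pm y_{\fp}+s\,l_{\fp})}{\pm\ell_{\fp}+sL_{\fp}} .
\]
Its derivative at $s=0$ is $(-1)^r\prod\ell_{\fp}^2$ times
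\begin{equation}
\label{an}
\lambda(l\circ\Nm)-\sum_{\fp}\Bigl(\frac{4B_{\fp}(y_{\fp},l_{\fp})}{\ell_{\fp}}-\frac{2L_{\fp}B_{\fp}(y_{\fp},y_{\fp})}{\ell_{\fp}^2}\Bigr).
\end{equation}

On the other hand, the pairing \eqref{pair} is functorial. So by Prop.\ \ref{prop:lead} we have $\langle z_+,z_-\rangle\in I^{2r}[1/p]$, and its part of degree $2r$ is the height pairing of the two leading terms. We evaluate it with \eqref{hq}. By Prop.\ \ref{prop:class} (a) and \eqref{gzinf}, the part of degree $2r$ of $\partial\theta$ is therefore $(-1)^r\prod\ell_{\fp}^2$ times
\begin{equation}
\label{alg}
A_0\Bigl(h_{l\circ\Nm}(\wP,\wP)-\sum_{\fp}\Bigl(\frac{4B^0_{\fp}(y_{\fp},l_{\fp})}{\ell_{\fp}}-\frac{2L_{\fp}B^0_{\fp}(y_{\fp},y_{\fp})}{\ell_{\fp}^2}\Bigr)\Bigr).
\end{equation}
The $\ell_{\fp}$ and the restrictions of the $y_{\fp}$ to the units are independent variables on $Y$. So we may compare the coefficients of $1$, $\ell_{\fp}^{-1}$ and $\ell_{\fp}^{-2}$ in \eqref{an} and \eqref{alg}. This gives the three assertions; for the last one we take the cyclotomic $l$.
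\end{proof}

We also note that, by \eqref{hq}, for $k=F$ or $K$ and $l\in\Hom(\Gamma_k,\bZ_p)$
\begin{equation}
\label{reg}
\frac{R_l(P)}{\prod_vm_v}=h_l(\wP,\wP)\prod_{v\in S_k}\ell_v(l)-\sum_{v\in S_k}B^0_v(l_v,l_v)\prod_{w\ne v}\ell_w(l),
\end{equation}
where $B_v^0=B_{\fp}^0$ for $v\mid\fp$. The ratio $R_l(P)/\hat h_k(P,P)$ is the same for all points of infinite order. So it suffices to prove \eqref{mainF} and \eqref{mainK} for the Heegner point.

\subsection{The main theorems}

\begin{theorem}
\label{thm:F}
Let $p$ be an odd prime and let $E$ be a modular elliptic curve over a totally real field $F$. Assume that $E$ has good ordinary or multiplicative reduction at all primes above $p$, and split multiplicative reduction at $r\ge1$ of them. Assume that $L(E,s)$ has a simple zero at $s=1$ and that {\rm (H)} holds. Then \eqref{mainF} holds for every $l\in\Hom(\Gamma_F,\bZ_p)$ and every $P\in E(F)$ of infinite order.
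\end{theorem}

\begin{proof}
We first choose $K$. We require that it is a CM field and that the primes above $p$ split. If $d$ is odd we require that all bad primes split. If $d$ is even we make one exception. At a prime $\fl\nmid p$ of potentially multiplicative reduction we require that $K_{\fl}$ is a field over which $E$ has split multiplicative reduction. In both cases the root number of $E/K$ is $-1$, so that of $E'$ is $+1$. By \cite[Thm.\ B]{fh} there is a field $K$ with these local components and with $L(E',1)\ne0$.

For $x\in X_F$ we compare the parts of degree $2r+1$ in $\theta_K(x\circ\Nm)=\theta_F(x)\theta'_F(x)$. By Prop.\ \ref{prop:shape} the series $\theta'_F$ begins with $e\rho\,L(E',1)\prod\ell_{\fp}(x)$, and $\theta_F$ has no terms of degree $\le r$. The polynomial $\prod\ell_{\fp}$ is nonzero on $X_F$, even if some $\sL_{\fp}$ should vanish. So we may cancel it, and we obtain
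\[
e\rho\,L(E',1)\,\theta_F^{(r+1)}(x)=\lambda(x\circ\Nm)\prod_{\fp}\ell_{\fp}(x)-2\sum_{\fp}B_{\fp}(x_{\fp},x_{\fp})\prod_{\fp'\ne\fp}\ell_{\fp'}(x).
\]
Now put $x=l$. We have $h_{l\circ\Nm}(\wP,\wP)=2h_l(\wP,\wP)$. So by Prop.\ \ref{prop:comp} and \eqref{reg} the right hand side is $2A_0R_l(P)/\prod m_{\fp}$. Since $L'(E/K,1)=L'(E,1)L(E',1)$ and $\hat h_K(P,P)=2\hat h_F(P,P)$ we get
\[
\theta_F^{(r+1)}(l)=e\rho\cdot\frac{R_l(P)}{\prod_{\fp}m_{\fp}}\cdot\frac{L'(E,1)}{\hat h_F(P,P)}.
\]
Together with \eqref{recover} this is \eqref{mainF}.
\end{proof}

\begin{theorem}
\label{thm:K}
Let $p$ be odd and let $E/F$ be modular, with reduction at $p$ as in Theorem \ref{thm:F}. Let $K/F$ be a CM quadratic extension in which all primes above $p$ split. Assume that $L(E/K,s)$ has a simple zero at $s=1$ and that $\sL_{\fp}\ne0$ for all $\fp\in S$. Then \eqref{mainK} holds for every $l\in\Hom(\Gamma_K,\bZ_p)$ and every $P\in E(K)$ of infinite order.
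\end{theorem}

\begin{proof}
After exchanging $E$ and $E'$ if necessary we are in the situation of section \ref{sec:heeg}. Write $l=l^+\circ\Nm+l^-$ with $l^+\in\Hom(\Gamma_F,\bZ_p)$ and $l^-\circ c=-l^-$. Both $\lambda$ and $l\mapsto h_l(\wP,\wP)$ are invariant under complex conjugation, so they vanish at $l^-$. Hence Prop.\ \ref{prop:comp} gives $\lambda(l)=A_0h_l(\wP,\wP)$ and $B_{\fp}=A_0B_{\fp}^0$. By \eqref{shape1} and \eqref{reg} we obtain $\theta_K^{(2r+1)}(l)=A_0R_l(P)/\prod_vm_v$. Now \eqref{mainK} follows from \eqref{recover}.
\end{proof}

\begin{remarks}
(a) Hypothesis (H) is used only to find a CM field $K$, split at the primes above $p$, over which $E$ has root number $-1$. Theorem \ref{thm:F} holds whenever such a field exists. There is none if $d$ is even and $\Pi_{\fl}$ is a principal series for every prime $\fl\nmid p$ of $F$. That case remains open.
\medskip

\noi (b) By Theorem \ref{thm:F} the cyclotomic $p$-adic $L$-function vanishes to order exactly $r+1$ if and only if $R_l(P)\ne0$. The nonvanishing of this regulator is expected, but it is not proved here.
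\end{remarks}

\end{document}
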